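# Unbounded KdV solutions with small analytic quasi-periodic data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deift conjectured that KdV solutions with almost periodic initial data are almost periodic in time. We disprove this for real-analytic quasi-periodic data. For generic frequencies and generic analytic profiles, however small, the solution is unbounded in time at every point of space. The conjecture also fails for sums of two cosines, and for entire data with any prescribed non-periodic frequency module. In the opposite direction, we prove that every solution with smooth bounded data grows more slowly than any power of time.

## 1. Introduction

We study real solutions of

$$u_t=6uu_x-u_{xxx},\qquad u(0,x)=v(x),\qquad x\in\mathbb R. \tag{1}$$

Deift [De, Problem 1] conjectured that $u$ is almost periodic in time whenever $v$ is almost periodic. We call $u$ *almost periodic in time* if, for all $R,\varepsilon>0$, there is a relatively dense set of $\tau$ such that

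$$|u(t+\tau,x)-u(t,x)|\le\varepsilon\qquad(t\in\mathbb R,\ |x|\le R).$$

If one can take $R=\infty$, we call $u$ *uniformly* almost periodic in time.

### Previous results

The conjecture holds for periodic data [MT], for rapidly approximable limit-periodic data [Eg], and for classes of reflectionless data [BDGL, EVY]. In particular, it holds for small analytic quasi-periodic data with Diophantine frequencies [DG, BDGL]. Kotani [Ko] constructed global classical solutions for all smooth almost periodic data. Zhang extended this to sufficiently smooth bounded data (see [KKZ]).

Two kinds of counterexample are known.

* Chapouto, Killip and Vişan [CKV] found continuous quasi-periodic data whose bounded solution becomes discontinuous. The mechanism is linear and requires non-summable Fourier coefficients. They also point out the lack of robust a priori bounds for (1).
* Damanik, Lukić, Volberg and Yuditskii [DLVY] proposed a program for a smooth counterexample. By a different method, Zhang [Z] recently obtained smooth *limit-periodic* counterexamples for KdV and defocusing NLS. (I have seen the details only for NLS.)

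To my knowledge, the conjecture remained open for smooth data with finitely many basic frequencies, and no unbounded solution with almost periodic data was known.

### New results

Let $C_b^\infty$ denote the real functions on $\mathbb R$ that are bounded together with all derivatives. For $\sigma>0$, let $W_\sigma$ be the weighted Wiener algebra of real functions on $(\mathbb R/2\pi\mathbb Z)^\nu$ with norm $\sum_k e^{\sigma|k|}|\hat U(k)|$. A set is *residual* if it contains a dense $G_\delta$. All solutions below are global, by Theorem D.

**Theorem A.** *Let $\nu\ge2$ and $\sigma>0$. For a residual set of $(\omega,U)\in\mathbb R^\nu\times W_\sigma$, the solution with $v(x)=U(\omega x)$ satisfies*

$$\limsup_{t\to\infty}u(t,x)=+\infty,\qquad \liminf_{t\to\infty}u(t,x)=-\infty\qquad\text{for every }x\in\mathbb R.$$

In particular, $U$ can be arbitrarily small. The linear Airy evolution of such data is almost periodic and bounded by $\|U\|_{W_\sigma}$, so the growth is a nonlinear effect.

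**Theorem B.** *There is $\varepsilon_0>0$ such that the following holds for all but countably many $\varepsilon\in(0,\varepsilon_0)$. For a residual set of $(\alpha,\phi)\in(5/4,\infty)\times\mathbb R/2\pi\mathbb Z$, the solution with*

$$v(x)=\varepsilon\big(\cos x+\cos(\alpha x+\phi)\big)$$

*is not almost periodic in time. For a residual set of $\alpha$, the solution with $v=\varepsilon(\cos x+\cos\alpha x)$ is not uniformly almost periodic in time.*

Next let $\Lambda$ be any countable dense subgroup of $\mathbb R$, for example $\mathbb Z+\sqrt2\,\mathbb Z$. By scaling we may assume $1\in\Lambda$. Let $W_\Lambda$ be the space of real functions $\sum_{\xi\in\Lambda,\,|\xi|\le1}c_\xi e^{i\xi x}$ with norm $\sum|c_\xi|$. Its elements are entire functions of $x$.

**Theorem C.** *Let $0<\varepsilon<\varepsilon_0$. For a residual set of $v$ in the ball $\|v-\varepsilon\cos x\|_{W_\Lambda}<\varepsilon/400$, the solution is not almost periodic in time.*

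Thus the Diophantine condition in [BDGL] cannot be dropped, even for two cosines. Nor can the exponential decay of the Fourier coefficients be weakened to summability.

**Theorem D.** *For every $v\in C_b^\infty$, (1) has a unique global solution whose derivatives of all orders are bounded on each strip $|t|\le T$. For every $\epsilon>0$,*

$$\|u(t)\|_\infty\le C(1+|t|)^\epsilon, \tag{2}$$

*where $C$ depends only on $\epsilon$ and finitely many of the norms $\|v^{(j)}\|_\infty$. If $v_n\to v$ locally uniformly and $(v_n)$ is bounded in $C_b^\infty$, then the solutions and their derivatives converge locally uniformly.*

In view of [Ko, KKZ], the main point of Theorem D is (2). The continuity statement shows that our solutions stay quasi-periodic in space when the data are. Indeed, if $u^\theta$ has data $U(\theta+\omega x)$, then $u^\theta(t,0)$ is continuous in $\theta$, and $u^0(t,x)=u^{\omega x}(t,0)$.

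### Method and credits

The Wiener algebra setting is that of Colin and Lannes [CL]. They separate fast and slow variables and measure modulations in the Wiener algebra, whose norm is invariant under dilation. They use this for very short pulses; we use it at the opposite scale. A modulation $\delta\cos\xi x$ has Wiener norm $\delta$ however small $\xi$ is. When it is slow enough, it sweeps each open spectral gap across an interval of length about $2\delta$. A small perturbation can therefore create an arbitrarily large total gap length, which the flow converts into amplitude. Lemma 6 resembles [CL] in removing nonresonant terms by one integration in the Wiener algebra.

Other ingredients come from elsewhere. The thin-band estimate in Lemma 3 is due to Avila [Av] and Damanik–Fillman–Lukić [DFL]. Baire's theorem is combined with Birkhoff coordinates and Kronecker's theorem in [Z]. The proof of Theorem D builds on the invariance of the modulus of the reflection coefficient [Ry], the trace formula of [GS], and Kotani's use of contours approaching the real axis.

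## 2. Standard facts

Write $H_v=-\partial_x^2+v$, and let $\mathbb C_+$ be the upper half-plane. If $u$ solves (1), so does its Galilean boost $u(t,x+6ct)+c$. Bounded solutions are determined by their initial data [CKV].

**(F1) Lax pair.** For a smooth solution $u$, the system

$$-\psi_{xx}+u\psi=z\psi,\qquad \psi_t=(2u+4z)\psi_x-u_x\psi \tag{3}$$

is compatible. Suppose the derivatives of $u$ are bounded on strips. Then the time propagator of $(\psi,\psi_x)$ and its inverse are bounded uniformly in $x$. Hence (3) preserves exponential dichotomies in $x$. In particular, $\operatorname{spec}H_{u(t)}$ is independent of $t$, and Weyl solutions evolve into Weyl solutions.

**(F2) Weyl functions.** For $z\in\mathbb C_+$, let $\psi_\pm$ be the solutions of $H_v\psi=z\psi$ that decay at $\pm\infty$, and put $m_\pm=\psi_\pm'/\psi_\pm$. Then $\pm m_\pm\in\mathbb C_+$ and $m_\pm'=v-z-m_\pm^2$. The diagonal Green function is $G=1/(m_--m_+)$. It is positive below the spectrum. For smooth periodic $v$, as $z\to-\infty$,

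$$\log\big(2\sqrt{-z}\,G\big)\sim\sum_{j\ge0}\Big(\tfrac12(-\tfrac14)^jv^{(2j)}+P_j\Big)z^{-j-1}, \tag{4}$$

where $P_0=0$ and $P_j$ is a polynomial in $v,\dots,v^{(2j-2)}$.

**(F3) Hill's operator** [MT]. Let $v$ be smooth and $P$-periodic with mean $[v]$. Its spectrum is $[\lambda_0,\infty)$ minus the gaps $(\lambda_{2n-1},\lambda_{2n})$, of lengths $\gamma_n\ge0$. The gap midpoints equal $(\pi n/P)^2+[v]+o(1)$, uniformly on bounded subsets of $H^1$.

The set $\operatorname{Iso}(v)$ of $P$-periodic potentials with the same $\lambda_j$ is translation invariant. Each $\tilde v\in\operatorname{Iso}(v)$ satisfies

$$\tilde v(0)=\lambda_0+\sum_n(\lambda_{2n-1}+\lambda_{2n}-2\mu_n),$$

where the $\mu_n$ are its Dirichlet eigenvalues. Every choice of $\mu_n\in[\lambda_{2n-1},\lambda_{2n}]$ occurs. Writing $\Gamma(v)=\sum\gamma_n$, we get for every $x$

$$\max_{\tilde v\in\operatorname{Iso}(v)}\tilde v(x)=\lambda_0+\Gamma(v),\qquad \min_{\tilde v\in\operatorname{Iso}(v)}\tilde v(x)=\lambda_0-\Gamma(v). \tag{5}$$

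**(F4) Birkhoff coordinates** [KP]. There is a real-analytic diffeomorphism $v\mapsto([v],(w_n)_{n\ge1})$ from $H^1(\mathbb R/P\mathbb Z)$ onto $\mathbb R\times\{w\in\mathbb C^{\mathbb N}:\sum n^3|w_n|^2<\infty\}$ with the following properties. Put $I_n=|w_n|^2/2$.

* $\operatorname{Iso}(v)$ is the compact torus on which $[v]$ and all $I_n$ are fixed.
* $I_n$ equals $\gamma_n^2$ times a nonvanishing analytic function of $v$.
* KdV acts by $w_n\mapsto e^{i\Omega_nt}w_n$. The frequency $\Omega_n$ is analytic in $([v],I)$ for the norm $\|I\|=\sum n^3|I_n|$.
* For $[v]=0$ one has, with a constant $c_P\ne0$,

$$\Omega_n=\Omega_n|_{I=0}-c_PI_n+O(\|I\|^2). \tag{6}$$

## 3. Proof of Theorem D

It suffices to prove (2), and bounds for all derivatives on strips, for smooth periodic $v$, with constants independent of the period. Indeed, any $v\in C_b^\infty$ is a local limit of periodic functions that are bounded in $C_b^\infty$. The Arzelà–Ascoli theorem and uniqueness then give existence, the bounds, and the continuity statement.

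So let $v$ be periodic. After a Galilean boost we may assume $v\ge1$. Then $H_{u(t)}\ge1$ for all $t$.

For $a,b\in\mathbb C_+$ put

$$Q(a,b)=\frac{|a-b|^2}{\operatorname{Im}a\operatorname{Im}b},\qquad r(a,b)=\frac{|a-b|}{|a-\bar b|},\qquad h(a)=\frac{1+|a|^2}{\operatorname{Im}a}.$$

If $d$ is the hyperbolic distance, then $r=\tanh(d/2)$ is a metric, $r^2=Q/(Q+4)$, and $h(a)=2\cosh d(a,i)$.

From now on $\eta=\operatorname{Im}z>0$. For the potential $u(t)$ we set

$$a=m_+,\qquad b=\overline{m_-},\qquad R(t,x,z)=r(a,b).$$

**Lemma 1.** *Let $\tilde a:\mathbb R\to\mathbb C_+$ be smooth with the same period as $u$, and let $e=\tilde a'+\tilde a^2-u+z$. Then $r(a,\tilde a)\le4\|e\|_\infty/\eta$. The same holds for $b$, with $\bar z$ in place of $z$.*

*Proof.* We may assume $\|e\|_\infty\le\eta/4$. For $Q=Q(a,\tilde a)$, the Riccati equation gives

$$Q'=Q\Big(\frac{\eta}{\operatorname{Im}a}+\frac{\eta-\operatorname{Im}e}{\operatorname{Im}\tilde a}\Big)-\frac{2\operatorname{Re}\big(\bar e(a-\tilde a)\big)}{\operatorname{Im}a\operatorname{Im}\tilde a}.$$

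At a maximum of $Q$ this yields $|a-\tilde a|\le2|e|\operatorname{Im}a/\eta$. There $\operatorname{Im}\tilde a\ge\frac12\operatorname{Im}a$, so $\max Q\le8\|e\|_\infty^2/\eta^2$. Now use $r^2\le Q/4$. For $b$, only the sign of $\eta$ in the identity changes. ∎

**Step 1: $R$ is initially small.** Fix $N$. The usual WKB recursion gives real differential polynomials $f_j$ in $v$ such that

$$\mu(x,k)=ik+\sum_{j=1}^{2N}f_j(x)(ik)^{-j}\quad\text{satisfies}\quad \mu'+\mu^2-v+k^2=O(|k|^{-2N}).$$

Let $z=k^2$ with $\operatorname{Re}k>0$, $\operatorname{Re}z\ge C$ and $\eta\le1$. Then $\mu(x,k)$ and $\mu(x,\bar k)$ have imaginary part at least 1 and differ by $O(\eta)$. Lemma 1 compares them with $a$ and $b$ respectively, and gives

$$R(0,x,z)\le C_N\big(\eta+|z|^{-N}/\eta\big). \tag{7}$$

**Step 2: $R$ is almost conserved.** By (3),

$$\partial_ta=\beta_0+\beta_1a+\beta_2a^2,$$

where $\beta_0=(2u+4z)(u-z)-u_{xx}$, $\beta_1=2u_x$ and $\beta_2=-2u-4z$. The function $b$ solves the same equation with conjugate coefficients.

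The real parts of the coefficients generate hyperbolic isometries, which do not change $d(a,b)$. The imaginary parts are $\eta(2u-8\operatorname{Re}z)$, $0$ and $-4\eta$. They contain no derivative of $u$. Hence, for almost every $t$,

$$|\partial_td(a,b)|\le C\eta(1+|u|+|z|)\big(h(a)+h(b)\big).$$

The function $M=(1+m_+m_-)/(m_--m_+)$ is holomorphic in $z$, and direct calculation gives

$$\operatorname{Im}M=\frac{h(a)+h(b)}{Q(a,b)+4}=\tfrac14(1-R^2)\big(h(a)+h(b)\big).$$

Since $R=\tanh(d/2)$, we conclude that

$$|\partial_tR|\le C\eta(1+|u|+|z|)\operatorname{Im}M. \tag{8}$$

We also need

$$\operatorname{Im}M(z)\le C(1+\|u\|_\infty)^{3/2}\qquad\text{for }|z-i|\le\tfrac12. \tag{9}$$

To see this, put $Y=8(1+\|u\|_\infty)$ and apply Lemma 1 at $z=iY$ with the constant $\tilde a=\sqrt Ye^{3\pi i/4}$. This gives $d(a(iY),i)\le\frac12\log Y+C$. By the Schwarz–Pick lemma, $d(a(z),a(iY))\le\log Y+C$ for $|z-i|\le\frac12$. So $h(a(z))\le CY^{3/2}$. The same argument applies to $b$, and (9) follows.

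**Step 3: integration along a curve.** Fix an integer $n\ge0$. Choose a smooth function $\chi$ that vanishes on $(-\infty,0]$, is positive on $(0,\infty)$, and equals $\lambda^{-n-3}$ for $\lambda\ge2$. Define

$$Z(\zeta)=\zeta+\frac\delta\pi\int\frac{\chi(s)}{s-\zeta}\,ds.$$

The integral is bounded and continuous on $\overline{\mathbb C_+}$. Take $\delta>0$ so small that $|Z(\zeta)-\zeta|\le\frac12$. Then $Z$ maps $\mathbb C_+$ into itself, and $\operatorname{Im}Z(\lambda)=\delta\chi(\lambda)$ for real $\lambda$. Set

$$B_n(t)=\sup_x\int_0^\infty(1+\lambda)^nR(t,x,Z(\lambda))\,d\lambda.$$

To estimate $B_n(0)$, use $R\le1$ for $\lambda\le C\delta^{-\epsilon/(n+1)}$, and use (7) with $N$ large on the rest. This gives $B_n(0)\le C\delta^{-\epsilon}$.

The function $\operatorname{Im}M\circ Z$ is positive and harmonic on $\mathbb C_+$. Therefore

$$\int_0^\infty\frac{\operatorname{Im}M(Z(\lambda))}{1+\lambda^2}\,d\lambda\le\pi\operatorname{Im}M(Z(i)).$$

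Together with (8) and (9), this yields

$$B_n(t)\le C\delta^{-\epsilon}+C\delta\,\Big|\int_0^t(1+\|u(s)\|_\infty)^{5/2}ds\Big|, \tag{10}$$

with $C$ independent of $\delta$ and of the period.

**Step 4: $B_n$ controls $u$.** Put $\xi(\lambda)=\frac1\pi\arg G(Z(\lambda))\in(0,1)$ for $\lambda>0$. Since $G=-1/(a-\bar b)$ and $\operatorname{Re}(a-\bar b)=\operatorname{Re}(a-b)$, we have

$$|1-2\xi|\le|\cos\pi\xi|\le R.$$

The function $G\circ Z$ maps $\mathbb C_+$ into itself and is positive on $(-\infty,0]$. Its exponential Herglotz representation gives

$$\log\big(2\sqrt{-\zeta}\,G(Z(\zeta))\big)=\int_0^\infty\frac{\xi(\lambda)-\frac12}{\lambda-\zeta}\,d\lambda.$$

There is no additive constant, because both sides tend to zero as $\zeta\to-\infty$.

Expand both sides through order $\zeta^{-n-1}$, using (4) and the expansion of $Z(\zeta)=\zeta+O(1/\zeta)$. The first coefficient gives $u=\int_0^\infty(1-2\xi)\,d\lambda$, so

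$$\|u(t)\|_\infty\le B_0(t).$$

For $1\le j\le n$, the coefficient of $\zeta^{-j-1}$ bounds $\partial_x^{2j}u$ in terms of $B_n$ and derivatives of order at most $2j-2$. Odd derivatives are bounded by interpolation. Thus $B_n$ controls all derivatives up to order $2n$.

Finally, let $T\ge1$. In (10) take $n=0$, $\epsilon\le1/5$ and $\delta=cT^{-2}$. As long as $\|u\|_\infty\le2C\delta^{-\epsilon}$ and $|t|\le T$, the last term of (10) is $O(\delta^{1/2}T)=O(\sqrt c)$. For small $c$, a continuity argument gives $\|u(t)\|_\infty\le C'T^{2\epsilon}$ on $[-T,T]$. This is (2). Applying (10) for each $n$ then bounds all derivatives on strips. ∎

## 4. Proof of Theorem A

Call $\omega$ *periodic* if $\omega=2\pi\mathbf n/P$ for some $P>0$ and some primitive vector $\mathbf n\in\mathbb Z^\nu$. Such vectors are dense in $\mathbb R^\nu$.

**Lemma 2.** *Let $\omega$ be periodic. For a residual set of $U\in W_\sigma$, all gaps of $v=U(\omega\,\cdot)$ are open, and for every $x$*

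$$\limsup_{t\to\infty}u(t,x)=\lambda_0+\Gamma(v),\qquad\liminf_{t\to\infty}u(t,x)=\lambda_0-\Gamma(v).$$

*Proof.* Consider the functions $I_n$, and the functions $\sum\ell_n\Omega_n$ for finitely supported integer sequences $\ell\ne0$. They are analytic on $H^1(\mathbb R/P\mathbb Z)$. None vanishes identically, by (F4) and (6).

The linear map $U\mapsto U(\omega\,\cdot)$ is bounded. It has dense range because $\mathbf n$ is primitive. So the pullbacks of these countably many functions have closed, nowhere dense zero sets in $W_\sigma$.

Outside these sets, all gaps are open and the $\Omega_n$ are rationally independent. By Kronecker's theorem, every forward half-orbit is then dense in $\operatorname{Iso}(v)$. Apply (5). ∎

Fix a periodic $\omega$. Since $\nu\ge2$, there is $k\in\mathbb Z^\nu\setminus\{0\}$ with $k\cdot\omega=0$. For $U\in W_\sigma$ and integers $L\ge1$, define

$$v_s(x)=U(\omega x+sk),\qquad \omega_L=\omega+\frac{2\pi}{LP}k,\qquad V_L(x)=U(\omega_Lx).$$

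Each $v_s$ has period $P$, and $V_L$ has period $LP$. We obtain $V_L$ from $v_s$ by letting $s=2\pi x/(LP)$ vary slowly. Let $\mathcal G$ be the union over $s$ of the open gaps of $v_s$.

**Lemma 3.** *For every compact interval $J$, the measure of $J\cap\mathcal G\cap\operatorname{spec}H_{V_L}$ tends to zero as $L\to\infty$.*

*Proof.* Let $N_L(E)$ be the largest norm of a transfer matrix of $H_{V_L}-E$ between two points of $[0,LP]$.

Fix $E\in\mathcal G$. For some $s_0\in(0,2\pi)$, the monodromy matrix of $v_{s_0}$ is hyperbolic. In an eigenbasis it is $\operatorname{diag}(\mu,\mu^{-1})$ with $|\mu|>1$. Every sufficiently close matrix preserves the cone $|y_2|\le|y_1|$ and multiplies $|y_1|$ there by at least $|\mu|^{1/2}$.

If $c$ is small and $L$ is large, the transfer matrices of $V_L$ over $[jP,(j+1)P]$ are this close whenever $|2\pi j/L-s_0|<c$. Hence $N_L(E)$ grows exponentially in $L$. By dominated convergence,

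$$|\{E\in J\cap\mathcal G:N_L(E)<L^2\}|\to0.$$

It remains to estimate the part of the spectrum where $N_L\ge L^2$. Parametrize the interior of a band as $E(\vartheta)$, $0<\vartheta<\pi$. Normalize the Bloch solutions by

$$\psi(x+LP)=e^{i\vartheta}\psi(x),\qquad\int_0^{LP}|\psi|^2=1.$$

The Hellmann–Feynman formula gives $E'(\vartheta)=2\operatorname{Im}(\bar\psi\psi')$. For $E\in J$, the differential equation and the normalization give $|\psi|+|\psi'|\le C$, uniformly in $L$.

The fundamental matrix formed from $\psi$ and $\bar\psi$ is thus bounded, and its determinant has modulus $|E'(\vartheta)|$. Therefore $N_L(E)\le C/|E'(\vartheta)|$. So the energies in $J$ with $N_L\ge L^2$ occupy measure at most $C/L^2$ in each band. By the min–max principle, only $O(L)$ bands meet $J$. ∎

**Lemma 4.** *If all gaps of $v_0$ are open and $s\mapsto[v_s]$ is not constant, then $\Gamma(V_L)\to\infty$.*

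*Proof.* The function $s\mapsto I_n(v_s)$ is analytic, $2\pi$-periodic and nonzero at $s=0$. So the $n$th gap is closed for only finitely many $s$ modulo $2\pi$. Hence $\mathcal G$ contains all but finitely many points of the interval swept out by the midpoint of this gap.

By (F3), these intervals are disjoint for large $n$, and their lengths tend to $\max_s[v_s]-\min_s[v_s]>0$. Thus $\mathcal G\cap[\|U\|_\infty,\infty)$ has infinite measure.

Since $\lambda_0(V_L)\le\|U\|_\infty$, Lemma 3 gives $\liminf\Gamma(V_L)\ge|J\cap\mathcal G|$ for every compact interval $J\subset[\|U\|_\infty,\infty)$. ∎

*Proof of Theorem A.* For $K\in\mathbb N$, let $\mathcal O_K$ be the set of $(\omega,U)$ with the following property: for every $|x|\le K$ there are $t,t'>K$ with $u(t,x)>K$ and $u(t',x)<-K$. By compactness, finitely many times suffice. So $\mathcal O_K$ is open by Theorem D.

To prove density, take a nonempty open set $\mathcal N\subset\mathbb R^\nu\times W_\sigma$. By Lemma 2, it contains a pair $(\omega,U)$ with $\omega$ periodic and all gaps of $v_0$ open.

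Adding $\delta\cos(k\cdot\theta)$ to $U$ adds the constant $\delta\cos(|k|^2s)$ to $v_s$. This changes no gap length. After such a perturbation, with $\delta$ arbitrarily small, the hypotheses of Lemma 4 hold. The size of this perturbation in $W_\sigma$ does not depend on $L$.

Choose $L$ so large that $(\omega_L,U)\in\mathcal N$ and

$$\Gamma(U(\omega_L\,\cdot))>K+\|U\|_\infty.$$

For fixed $\omega_L$, the left side is a sum of continuous nonnegative functions of $U$. So the inequality survives small changes of $U$. Since $\omega_L$ is periodic, we may move $U$ into the residual set of Lemma 2 for $\omega_L$. As $|\lambda_0|\le\|U\|_\infty$, the resulting pair lies in $\mathcal N\cap\mathcal O_K$.

By Baire's theorem, $\bigcap_K\mathcal O_K$ is the required residual set. ∎

## 5. An obstruction to almost periodicity

Theorems B and C leave too little freedom to use Lemma 2. Instead we follow the phase of a Weyl solution at the energy $E=1/4$.

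Let $v\in C_b^\infty$ with $E\notin\operatorname{spec}H_v$. Let $\psi$ be a nonzero real solution of (3) at $z=E$ that decays as $x\to+\infty$. Let $\varphi(t,x)$ be a continuous argument of $\psi_x+i\psi$. Modulo $\pi$, the angle $\varphi(t,x)$ depends only on the potential $u(t,x+\cdot)$; we call it the *Weyl angle*. Put

$$\Phi_v(t)=\varphi(t,0)-\varphi(0,0),\qquad\rho(v)=\lim_{t\to\infty}\Phi_v(t)/t,$$

whenever the limit exists. By (2),

$$|\varphi_x|=|\cos^2\varphi+(E-u)\sin^2\varphi|\le C(1+|t|)^{1/2}. \tag{11}$$

Hence **$\rho$ is invariant under translations of $v$.**

Fix constants $C_j$ and $c>0$. Let $\mathcal F$ be the set of $v$ with $\|v^{(j)}\|_\infty\le C_j$ for all $j$ and $\operatorname{dist}(E,\operatorname{spec}H_v)\ge c$. Give $\mathcal F$ the topology of locally uniform convergence, and define

$$\mathcal F_K=\{v\in\mathcal F:\ \rho(v)\text{ exists and }|\Phi_v(t)-\rho(v)t|\le K\text{ for all }t\}.$$

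**Lemma 5.** *Each $\mathcal F_K$ is closed in $\mathcal F$, and $\rho$ is continuous on it. If $v\in\mathcal F$ and its solution is almost periodic in time, then $v\in\mathcal F_K$ for some $K$.*

*Proof.* We first prove a continuity property. Suppose that bounded continuous potentials $v_n$ converge locally uniformly to $v_*$, which need not be bounded. Suppose also that their spectra lie in $[-C,\infty)\setminus(E-c,E+c)$. We claim that their Weyl angles at $x=0$ converge to that of $v_*$.

The operator $H_{v_*}$ is bounded below on $C_c^\infty$. It is therefore essentially self-adjoint there, by the Glazman–Povzner–Wienholtz theorem. So $H_{v_n}\to H_{v_*}$ in the strong resolvent sense. The common gap passes to the limit, and $(H_{v_n}-E)^{-1}\to(H_{v_*}-E)^{-1}$ strongly.

Choose $f\in C_c((-\infty,0))$ such that $(H_{v_*}-E)^{-1}f$ does not vanish identically on $[0,\infty)$. To the right of the support of $f$, the functions $(H_{v_n}-E)^{-1}f$ are decaying solutions. They converge in $L^2$, hence in $C^1$ near $0$ by the differential equation. This proves the claim.

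By the claim, (3) and Theorem D, $\Phi_v(t)$ is continuous in $v\in\mathcal F$ for each $t$. On $\mathcal F_K$ we have $|\rho(v)-\Phi_v(t)/t|\le K/|t|$. The first two assertions follow.

If $u$ is almost periodic in time, then $\{u(t)\}$ has compact closure in $C(\mathbb R)$. By the claim and (F1), the Weyl angle extends continuously to this closure. Hence $e^{2i\varphi(t,0)}$ is almost periodic. By Bohr's theorem [Bo], the argument of a unimodular almost periodic function is a linear function plus a bounded one. ∎

The next lemma provides the gap.

**Lemma 6.** *There is $\varepsilon_0>0$ with the following property. Let $0<\varepsilon<\varepsilon_0$ and $v=\varepsilon g+f$, where*

$$g=\cos x+\beta\cos(\alpha x+\phi),\qquad0\le\beta\le1,\quad\alpha\ge5/4,$$

*and $f$ is real and continuous with $\|f\|_\infty\le\varepsilon/100$. Then $1/4\notin\operatorname{spec}H_v$, and $\varphi(0,x)=x/2+O(1)$.*

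Since $f$ may include a constant, this also bounds the distance from $1/4$ to the spectrum from below.

*Proof.* Introduce envelopes $y=(y_1,y_2)$ by

$$\psi=y_1\cos\tfrac x2+y_2\sin\tfrac x2,\qquad2\psi'=-y_1\sin\tfrac x2+y_2\cos\tfrac x2.$$

The equation $H_v\psi=\psi/4$ becomes $y'=vNy$, where

$$N=\begin{pmatrix}-\sin x&\cos x-1\\ \cos x+1&\sin x\end{pmatrix},\qquad\|N\|=2.$$

The mean of $gN$ is $N_0=\frac12\begin{pmatrix}0&1\\1&0\end{pmatrix}$, and its other frequencies have modulus at least $1/4$. Thus $gN-N_0$ has a primitive $F$ whose Wiener norm is bounded by an absolute constant.

Substituting $y=(1+\varepsilon F)\tilde y$ gives

$$\tilde y'=(\varepsilon N_0+\mathcal E)\tilde y,\qquad\|\mathcal E\|\le C\varepsilon^2+3\|f\|_\infty\le\varepsilon/20.$$

The symmetric matrix $\varepsilon N_0$ has eigenvalues $\pm\varepsilon/2$. So this system has an exponential dichotomy, by the roughness theorem [Co].

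Moreover, $(\tilde y_1\tilde y_2)'\ge\frac\varepsilon4|\tilde y|^2$. The decaying solution therefore has $\tilde y_1\tilde y_2<0$ everywhere and stays in one quadrant. Hence $\arg y$ is bounded, which gives $\varphi(0,x)=x/2+O(1)$. ∎

## 6. Proof of Theorem C

By Lemma 6, the ball in the theorem lies in a family $\mathcal F$ with $c=\varepsilon/200$. By Lemma 5, it suffices to show that no $\mathcal F_K$ contains an open sub-ball. Suppose it contains one, $O$, with centre $v$ and radius $2\delta$.

The map $y\mapsto v(\cdot+y)\in W_\Lambda$ is almost periodic. Choose $x_n\to\infty$ with $v(\cdot+x_n)\to v$ in $W_\Lambda$. Since $\Lambda$ is dense, we can choose $\xi_n\in\Lambda$ with $\xi_nx_n\to\pi$. Put

$$v_n=v+\delta\cos\xi_nx.$$

The added term has norm $\delta$ for all large $n$. So both $v_n$ and $v_n(\cdot+x_n)$ eventually lie in $O$. They converge locally uniformly to $v+\delta$ and $v-\delta$ respectively. Translation invariance and continuity of $\rho$ give

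$$\rho(v+\delta)=\rho(v-\delta). \tag{12}$$

We now compute both sides. The set of $y$ with $v(\cdot+y)\in O$ is relatively dense. For these $y$,

$$|\varphi(t,y)-\varphi(0,y)-\rho(v)t|\le K.$$

By Lemma 6 and (11), it follows that, uniformly in $x$,

$$\varphi(t,x)=x/2+\rho(v)t+O\big((1+|t|)^{1/2}\big).$$

Let $\varphi^\pm$ be the corresponding angles for the same solution $u$ at the energies $E\mp\delta$. These energies lie in the same gap as $E$.

Weyl angles at two different energies in one gap never agree modulo $\pi$. Otherwise a half-line operator would have two eigenvalues in that gap. This is impossible, because imposing one boundary condition on both sides of a point is a rank-one perturbation of the resolvent. Hence $\varphi^\pm-\varphi$ is bounded.

By Galilean invariance, $\Phi_{v\pm\delta}(t)=\varphi^\pm(t,\pm6\delta t)-\varphi^\pm(0,0)$. Therefore $\rho(v\pm\delta)=\rho(v)\pm3\delta$, contradicting (12). ∎

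## 7. Proof of Theorem B

For rational $\alpha$, we show that $\rho$ depends on the relative phase $\phi$.

**Lemma 7.** *Fix $P>0$ and $p\ge1$. There is an integer $m\ne0$ such that $2\rho(v)=m\,\Omega_p(v)$ whenever $v$ is smooth and $P$-periodic and $E$ lies in its $p$th gap.*

*Proof.* Consider the space of pairs $(v,E')$ with $v\in H^1(\mathbb R/P\mathbb Z)$ and $E'$ in the open $p$th gap of $v$. By (F4), the map $w_p/|w_p|$ is a homotopy equivalence from this space to the circle.

The Weyl angle at $x=0$ describes the stable line of the monodromy matrix, so it is continuous on this space. Hence

$$e^{2i\varphi}=(w_p/|w_p|)^m e^{i\chi}$$

for an integer $m$ and a continuous real function $\chi$. Along the loop $y\mapsto v(\cdot+y)$, $0\le y\le P$, the left side winds $p$ times. So $m\ne0$. Finally, $\chi$ is bounded on the compact set $\operatorname{Iso}(v)\times\{E\}$, and $w_p$ rotates with frequency $\Omega_p$. ∎

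**Lemma 8.** *Let $q$ be an odd prime and $1\le p<q$, and use the period $2\pi$. For all but countably many real $\kappa$, the analytic function*

$$\phi\mapsto\Omega_p\big(\kappa\cos px+\kappa\cos(qx+\phi)\big)$$

*is not constant.*

*Proof.* Near zero, $\Omega_p$ extends holomorphically in the coefficients of $e^{\pm ipx}$ and $e^{\pm iqx}$. Let $A$ and $B$ be the coefficients of $e^{ipx}$ and $e^{-iqx}$. By translation invariance, the monomial of lowest degree that can contribute to the Fourier mode $e^{-ip\phi}$ is $X=A^qB^p$.

It suffices to show that $X$ has a nonzero coefficient in $\Omega_p$. That Fourier coefficient is then a nonzero analytic function of $\kappa\in\mathbb R$, so it has only countably many zeros.

Restrict to the complex potentials $v=Ae^{ipx}+Be^{-iqx}$. Every translation-invariant holomorphic function is now a power series in $X$. In particular, $\|I\|=O(|X|)$. By (F4) and (6), it is enough to prove that $\gamma_p^2=cX+o(X)$ with $c\ne0$.

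*Reduction to a path sum.* The gap endpoints are the two eigenvalues near $p^2/4$ of $H_v$ on the span of $e^{imx}$, $m\in p/2+\mathbb Z$. Taking the Schur complement onto the modes $m=\pm p/2$, they are the roots of

$$\det\big(\lambda-p^2/4-T(\lambda)\big)=0.$$

By the Neumann series, the entries of the $2\times2$ matrix $T$ are sums over paths between the points $\pm p/2$ that avoid these points in between. The steps are $+p$, with weight $A$, and $-q$, with weight $B$. Each intermediate point $m$ has weight $(\lambda-m^2)^{-1}$.

Counting steps shows the following.

* The diagonal entries are $O(X)$.
* The entry from $-p/2$ to $p/2$ is $A(1+O(X))$.
* The entry from $p/2$ to $-p/2$ is $A^{q-1}B^p(S(\lambda)+O(X))$, where $S$ collects the paths with $q-1$ steps $+p$ and $p$ steps $-q$.

Put $S_0=S(p^2/4)$. If $S_0\ne0$, the roots are $p^2/4\pm\sqrt{S_0X}\,(1+o(1))$. Then $\gamma_p^2=4S_0X+o(X)$, as required.

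*The path sum is nonzero.* Encode the paths as monotone lattice paths from $(0,0)$ to $(q-1,p)$. The vertex $(j,l)$ represents $m=p/2+jp-lq$. Since $p$ and $q$ are coprime, no interior vertex represents $\pm p/2$. Thus

$$S_0=\pm\sum_{\text{paths}}\ \prod_{\text{interior }(j,l)}\frac1{D(j,l)},\qquad D(j,l)=(jp-lq)\big((j+1)p-lq\big).$$

The terms can have different signs, so we work modulo $q$:

* For $1\le j\le q-2$, $D(j,l)\equiv j(j+1)p^2\not\equiv0$.
* For $1\le l\le p$, $D(0,l)/q\equiv-pl\not\equiv0$.
* For $0\le l<p$, $D(q-1,l)/q\equiv-p(p-l)\not\equiv0$.

So the power of $q$ in the denominator of a path equals its number of vertical steps in the columns $j=0$ and $j=q-1$. This number is at most $p$. Equality holds exactly for the paths with $l$ vertical steps in the first column and $p-l$ in the last, where $0\le l\le p$.

Hence $q^pS_0$ has denominator prime to $q$. Modulo $q$, it is a nonzero multiple of

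$$\sum_{l=0}^p\frac1{l!\,(p-l)!}=\frac{2^p}{p!}\not\equiv0.$$

Therefore $S_0\ne0$. ∎

*Proof of Theorem B.* Exclude the countably many $\varepsilon$ for which $\kappa=p^2\varepsilon$ is exceptional in Lemma 8 for some pair $(p,q)$.

For $\alpha$ in a bounded range, the data lie in a family $\mathcal F$ by Lemma 6, and they depend continuously on $(\alpha,\phi)$. By Lemma 5, it suffices to show that no $\mathcal F_K$ contains all the data from an open box $J_1\times J_2$ of parameters. Suppose one does. Then $\rho(\alpha,\phi)$ is continuous on the box.

Translation by $2\pi n$ replaces $\phi$ by $\phi+2\pi n\alpha$. For irrational $\alpha$ these phases are dense, so $\rho(\alpha,\cdot)$ is constant on $J_2$. By continuity, this holds for every $\alpha\in J_1$.

Choose $\alpha=q/p\in J_1$ with $q$ an odd prime; such fractions are dense in $(1,\infty)$. The data have period $2\pi p$. Since $\varphi(0,x)=x/2+O(1)$, the Weyl solution has $p$ zeros per period, so $E$ lies in the $p$th gap.

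By Lemma 7, $\Omega_p$ is constant for $\phi\in J_2$. By analyticity, it is constant for all $\phi$. The KdV scaling $v(x)\mapsto p^2v(px)$ now contradicts Lemma 8. This proves the first assertion.

For the second, suppose that $\alpha$ is irrational and that the solution with $\phi=0$ is uniformly almost periodic in time. Its almost periods are shared by its spatial translates and by their local limits. By Theorem D, the solution is then almost periodic in time for every $\phi$. By the first assertion and the Kuratowski–Ulam theorem, this happens only for a meagre set of $\alpha$. ∎

## 8. What remains open

The examples come from Baire's theorem, so we obtain no explicit frequencies in Theorems A and B and no lower bound on the growth rate. We also do not decide the conjecture for *large* analytic data with Diophantine frequencies.
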